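\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{problem}[theorem]{Problem}

\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hom}{\mathcal{H}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cs}{\mbox{$(\C/\!\sim_B)$}}
\newcommand{\emb}{\sqsubseteq^i_B}
\newcommand{\cat}{{}^\frown}

\begin{document}

\title[Meets and joins]{On meets and joins of countable Borel equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

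\begin{abstract}
This paper concerns $\cs$, the poset of countable Borel equivalence relations under Borel reducibility. We first construct a dimension function on an initial segment of this poset, analogous to the cardinal-valued dimension function of a von Neumann algebra. With it we exhibit two treeable relations which have neither a greatest lower bound nor a least upper bound, even among all analytic equivalence relations. Thus $\cs$ is not a lattice, which answers a question of Kechris and Macdonald. We close by showing that the dimensions do form a complete lattice once null sets are ignored.
\end{abstract}

\maketitle

\section{Introduction} \label{S:intro}

Let $\C$ be the class of countable Borel equivalence relations on standard Borel spaces, $\leq_B$ the preorder of Borel reducibility, and $\sim_B$ bireducibility. The poset $\cs$ records the possible sizes of quotient spaces, much as Murray-von Neumann equivalence classes record the possible sizes of projections. Here we push this analogy far enough to obtain a dimension function, and we use it to decide whether $\cs$ is a lattice.

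Section \ref{S:back} collects the results that we quote. Sections \ref{S:rigid} and \ref{S:dim} construct the dimension function, Section \ref{S:lat} contains the main theorem, and Section \ref{S:null} compares it with the measurable situation. We begin with the two problems that organize the paper.

\smallskip

\textsc{Order.} Adams and Kechris (\cite{AK}) showed that $\cs$ is complicated: it contains a copy of the Borel subsets of $\R$, ordered by inclusion. Kechris and Macdonald (\cite{KM}) discovered that it nevertheless obeys strong laws. With disjoint union as addition, it is a cardinal algebra in the sense of Tarski (\cite{Ta}). Consequently increasing sequences have suprema, and whenever each member of one countable set lies below each member of another, some element lies between the two sets. They left open the following question (see also \cite{K2}).

\begin{problem} \label{P:lat}
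Is $\cs$ a lattice?
\end{problem}

The closest earlier result points toward a positive answer. Chen and Kechris (\cite{CK}) proved that the universally structurable relations form a countably complete distributive lattice, and in this way they found incomparable relations which have a meet. We know of no earlier example of a pair without a meet, or without a join. Interpolation explains part of the difficulty: countably many common lower bounds are always dominated by another one, so an obstruction has to involve uncountably many bounds at once.

We answer Problem \ref{P:lat} negatively. Theorem \ref{T:main} gives a single pair of treeable relations with no meet and no join. It does not help to admit arbitrary Borel or analytic equivalence relations as bounds, nor to replace reductions by embeddings or invariant embeddings. So none of the resulting posets is even a semilattice.

\smallskip

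\textsc{Parameterization.} Our method has a parallel in Sherman's solution of the corresponding problem for von Neumann algebras (\cite{S}), where the equivalence classes of projections always form a complete lattice. Following Tomiyama (\cite{To}), he represents a class by a cardinal-valued function on the spectrum of the center. His key step is to give up the pointwise operations on these functions. Meets and joins are computed instead one cardinal at a time, in the complete Boolean algebra of central projections. In our setting one may pose

\begin{problem} \label{P:dim}
Is there a dimension function which converts Borel reducibility into a comparison of multiplicities over a ``center''?
\end{problem}

We construct one on the initial segment below a certain treeable relation $\E$. The center is a Cantor set $X$ of mutually incomparable ergodic relations, and the dimension of $R$ describes the copies of each $x \in X$ that occur in $R$. As in \cite{S}, a pointwise count is not the right object. We retain the set of all copies, as an analytic set fibered over $X$, and compare two such sets by fiberwise Borel injections. Lattice questions then become questions about the center. But the Borel subsets of $X$ do not form a complete Boolean algebra, and here the two theories part ways. When they are replaced by a measure algebra, Sherman's construction goes through (Proposition \ref{T:null}).

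Several ingredients are borrowed. The idea of summing a rigid family over a plane set, so that a failure of uniformization obstructs reducibility, is due to Adams and Kechris (\cite{AK}; see also \cite{H1}). Relations whose finite multiples can be told apart were first found by Thomas (\cite{Th}). The counting argument in Section \ref{S:rigid} follows Hjorth (\cite{H2}) and Conley and Miller (\cite{CM}). The new point is that dimension can be defined, monotonically, for \textit{every} relation reducible to $\E$. This is what Problem \ref{P:lat} requires, since a meet or join of two such sums has no reason to be a sum of the same kind.

\section{Background} \label{S:back}

All equivalence relations in this paper live on standard Borel spaces. Let $R$ and $R'$ be equivalence relations on $\Omega$ and $\Omega'$. A map $f: \Omega \to \Omega'$ is a \textit{homomorphism} if $\omega_1 \mathrel{R} \omega_2$ implies $f(\omega_1) \mathrel{R'} f(\omega_2)$, and a \textit{reduction} if the converse holds as well. We write $R \leq_B R'$ if there is a Borel reduction, and $R \emb R'$ if there is an injective Borel reduction with $R'$-invariant range. The saturation of a set $P$ is denoted by $[P]$ when the relation is understood.

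A Borel equivalence relation is \textit{countable} if its classes are countable. It is then \textit{treeable} if its classes are the components of an acyclic Borel graph, and \textit{hyperfinite} if it is an increasing union of a sequence of Borel equivalence relations with finite classes. Two standard facts will be needed (\cite{JKL}): hyperfiniteness passes from a Borel set to its saturation, and a free probability-measure-preserving action of a nonamenable group is not hyperfinite on any conull set.

For descriptive set theory we refer to \cite{K1}. If $P \subseteq \Omega \times \Omega'$, we write $P_\omega$ for its section over $\omega \in \Omega$. Analytic sets are universally measurable and have the Baire property. We also use the following.
\begin{itemize}
\item (Lusin-Novikov, \cite[18.10]{K1}) A Borel set with countable sections is a countable union of graphs of partial Borel functions with Borel domains. In particular a countable-to-one Borel map has Borel range.
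\item (Jankov-von Neumann, \cite[18.1]{K1}) If $P$ is analytic and almost all of its sections are nonempty for some Borel probability measure on $\Omega$, then $P$ contains the graph of a Borel function defined on a conull Borel set.
\item (Kond\^{o}-Tugu\'{e}, \cite[29.26]{K1}) If $P$ is analytic and $\nu$ is a Borel probability measure on $\Omega'$, then $\{\omega \mid \nu(P_\omega) = 1\}$ is analytic. This set is Borel when $P$ is Borel (\cite[17.25]{K1}).
\end{itemize}

Throughout, $Y$ is the Baire space $\N^\N$, and $n \cat y$ is the sequence $y$ preceded by $n$. The next lemma is a familiar form of the separation theorem.

\begin{lemma} \label{T:extend}
If $P \subseteq \Omega \times Y$ is analytic and each section has at most one point, then $P$ is contained in the graph of a Borel function $\Omega \to Y$.
\end{lemma}

\begin{proof}
Fix $n$. The sets $\{\omega \mid \exists y \in P_\omega, \: y(n) = k\}$, $k \in \N$, are analytic and pairwise disjoint, so they are contained in pairwise disjoint Borel sets $B_{n,k}$ (\cite[14.9]{K1}). Let the $n$th coordinate of our function be $k$ on $B_{n,k}$, and $0$ off these sets.
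\end{proof}

Let $\Gamma = SL_2(\Z)$ act on $\T^2$ in the usual way, preserving Haar measure $\mu$, and let $E_\Gamma$ be the orbit equivalence relation. Our one substantial tool is the \textit{projective separability} of $E_\Gamma$. We state it only for maps with conull domain.

\begin{theorem} \label{T:cm} $($\cite{CM}$)$
Let $R$ be a countable Borel equivalence relation with a quasi-invariant probability measure $\nu$, and suppose that $R$ is not hyperfinite on any non-null Borel set. Then the set of countable-to-one Borel homomorphisms from conull restrictions of $R$ to $E_\Gamma$ is separable for the pseudometric
$$d(\varphi, \psi) = \nu(\{\omega \mid \varphi(\omega) \neq \psi(\omega)\}).$$
\end{theorem}

\section{A rigid family of treeable relations} \label{S:rigid}

Let $Z_0 \subseteq \T^2$ be the set of points with trivial stabilizer in $\Gamma$. It is Borel, invariant, and conull. Fix a free subgroup $\Lambda$ of $\Gamma$ with basis $a, b, c_0, c_1, \dots$, and put
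$$\Lambda_* = \langle a, b \rangle, \qquad \Lambda_t = \langle a, b, c_k \mid t(k) = 1 \rangle \quad (t \in 2^\N).$$
Write $E_*$ and $E_t$ for the orbit equivalence relations of these groups on $Z_0$, so that $E_* \subseteq E_t \subseteq E_\Gamma$.

The stabilizer in $\Gamma$ of a nontrivial character of $\T^2$ is cyclic. Hence $\Lambda_*$ has only infinite orbits on the nontrivial characters, and it acts ergodically. It follows that every $E_t$ is ergodic, and that $E_*$ is not hyperfinite on any non-null Borel set.

Let $\Hom$ be the set of countable-to-one Borel homomorphisms from conull restrictions of $E_*$ to $E_\Gamma$. By Theorem \ref{T:cm} we may fix a sequence $\{\varphi_n\} \subseteq \Hom$ such that
\begin{equation} \label{E:dense}
\text{each $\varphi \in \Hom$ agrees with some $\varphi_n$ on a set of measure $> \tfrac12$.}
\end{equation}
Observe that any Borel reduction of a conull restriction of $E_t$ to $E_s$ belongs to $\Hom$. (Its fibers lie in $E_t$-classes, so they are countable.)

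We need two lemmas. The first prevents one of these relations from hiding in a null part of another.

\begin{lemma} \label{T:nonnull}
There is a $\Gamma$-invariant conull Borel set $Z \subseteq Z_0$ such that every $\varphi \in \Hom$ with values in $Z$ has non-null range.
\end{lemma}

\begin{proof}
Let $N_n$ be a $\mu$-null Borel set which carries the singular part of $(\varphi_n)_* \mu$, and set
$$Z = Z_0 \setminus \bigcup_n \Gamma N_n.$$
Suppose that $\varphi \in \Hom$ has range $P \subseteq Z$. Then $P$ is Borel, and by \eqref{E:dense} there is an $n$ with $((\varphi_n)_* \mu)(P) > \frac12$. Since $P$ misses $N_n$, the absolutely continuous part of $(\varphi_n)_*\mu$ gives it positive measure. So $\mu(P) > 0$.
\end{proof}

\begin{lemma} \label{T:meager}
The set of pairs $(t,s) \in 2^\N \times 2^\N$ for which some conull restriction of $E_t$ is Borel reducible to $E_s$ is meager.
\end{lemma}

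\begin{proof}
For $g \in \Lambda$ define an element of the measure algebra of $\mu$ by
$$C_n(g,s) = \bigcup_{h \in \Lambda_s} \{z \mid \varphi_n(gz) = h \varphi_n(z)\}.$$
For each $h \in \Lambda$ the set $\{s \mid h \in \Lambda_s\}$ is clopen, so $C_n(g,s)$ is a Borel function of $s$. Let $Q_n$ be the set of pairs $(t,s)$ for which there is a $B$ in the measure algebra, with $\mu(B) > \frac12$, such that for all $g \in \Lambda$,
\begin{equation} \label{E:witness}
B \cap g^{-1}B \subseteq
\begin{cases}
C_n(g,s), & g \in \Lambda_t; \\
\T^2 \setminus C_n(g,s), & g \notin \Lambda_t.
\end{cases}
\end{equation}
These are Borel conditions on $(t,s,B)$, so $Q_n$ is analytic.

Suppose that $\varphi$ reduces a conull restriction of $E_t$ to $E_s$. Choose $n$ as in \eqref{E:dense}, and let $B$ be the set where $\varphi = \varphi_n$. For $z \in B \cap g^{-1}B$, freeness gives
$$\varphi_n(gz) \in \Lambda_s \varphi_n(z) \iff gz \in \Lambda_t z \iff g \in \Lambda_t.$$
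Thus $(t,s) \in Q_n$, and it is enough to prove that each $Q_n$ is meager. By the Kuratowski-Ulam theorem (\cite[8.41]{K1}), this will follow if for every $s$ there is at most one $t$ with $(t,s) \in Q_n$.

So let $(t,s)$ and $(t',s)$ belong to $Q_n$, with witnesses $B$ and $B'$. The set $B'' = B \cap B'$ is not null, and \eqref{E:witness} shows that
\begin{equation} \label{E:same}
\mu(B'' \cap g^{-1} B'') > 0 \quad \Rightarrow \quad (g \in \Lambda_t \iff g \in \Lambda_{t'}).
\end{equation}
Fix $k$. Since $\Lambda_* B''$ is conull, there are $g_1, g_2 \in \Lambda_*$ with
$$\mu(g_1 B'' \cap c_k^{-1} g_2 B'') > 0.$$
Then \eqref{E:same} applies to $g = g_2^{-1} c_k g_1$. Both $\Lambda_t$ and $\Lambda_{t'}$ contain $g_1$ and $g_2$, so $c_k \in \Lambda_t$ if and only if $c_k \in \Lambda_{t'}$. This says that $t(k) = t'(k)$, and $k$ was arbitrary.
\end{proof}

\begin{proposition} \label{T:family}
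There is a Cantor set $X \subseteq 2^\N$ with the following property. If $t,s \in X$, $W \subseteq Z$ is a conull Borel set, and $\varphi: W \to Z$ is a Borel reduction of $E_t|W$ to $E_s$, then $t = s$ and $\Lambda_s \varphi(W)$ is conull.
\end{proposition}

\begin{proof}
By Mycielski's theorem (\cite[19.1]{K1}), there is a Cantor set $X$ such that no pair of distinct points of $X$ belongs to the meager set of Lemma \ref{T:meager}. This gives $t=s$. The second conclusion follows from Lemma \ref{T:nonnull} and the ergodicity of $E_s$.
\end{proof}

\begin{convention} \label{C}
From now on $X$ and $Z$ are fixed as above, and $\E$ is the equivalence relation on $X \times Y \times Z$ given by
$$(x,y,z) \mathrel{\E} (x',y',z') \iff x = x', \; y = y', \; z' \in \Lambda_x z.$$
A set of the form $\{x\} \times \{y\} \times Z$ is called a \textit{leaf}, and it carries the measure $\mu$.
\end{convention}

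The relation $\E$ is countable and Borel. It is also treeable: join $(x,y,z)$ to $(x,y,g^{\pm 1}z)$ whenever $g$ belongs to the given basis of $\Lambda_x$.

\begin{corollary} \label{T:leaf}
Let $x \in X$, let $W \subseteq Z$ be a conull Borel set, and let $k$ be a Borel reduction of $E_x|W$ to $\E$. Then there is a $y \in Y$ such that $k$ maps almost all of $W$ into the leaf $\{x\} \times \{y\} \times Z$, and $[k(W)]$ contains almost all of this leaf.
\end{corollary}

\begin{proof}
The first two coordinates of $k$ are $E_x$-invariant, so they take a constant value $(x',y)$ on a conull Borel subset of $W$. On this subset the third coordinate is a reduction of $E_x$ to $E_{x'}$. Apply Proposition \ref{T:family}.
\end{proof}

\section{From reducibility to dimension} \label{S:dim}

We first describe the objects which will serve as dimensions. They play the role of the cardinal-valued functions in \cite{S}, with the cardinal at $x$ replaced by an actual set.

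\begin{definition} \label{D:bundle}
A \textbf{bundle} is an analytic subset of $X \times Y$. For bundles $A$ and $B$, we write $A \preccurlyeq B$ if there is a Borel map $\theta: X \times Y \to Y$ such that, for every $x \in X$, $\theta(x, \cdot)$ maps $A_x$ injectively into $B_x$. We write $A \sim B$ if $A \preccurlyeq B \preccurlyeq A$. The sum of a finite or infinite sequence of bundles is
$$\bigoplus_n A_n = \{(x, n \cat y) \mid (x,y) \in A_n\}.$$
\end{definition}

Clearly $\preccurlyeq$ is a preorder. To a \textit{Borel} bundle $A$ we associate the treeable relation
$$\E_A = \E | (A \times Z).$$
If $\theta$ witnesses $A \preccurlyeq B$ for Borel bundles, then $(x,y,z) \mapsto (x, \theta(x,y), z)$ is an injective Borel reduction with invariant range. Therefore
\begin{equation} \label{E:easy}
A \preccurlyeq B \quad \Rightarrow \quad \E_A \emb \E_B.
\end{equation}

To go in the other direction, we record which leaves a relation fills up.

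\begin{definition} \label{D:dim}
Let $R$ be an equivalence relation on $\Omega$, and let $f$ be a Borel reduction of $R$ to $\E$. The \textbf{dimension} of $R$, computed from $f$, is
$$D_f = \{(x,y) \mid (x,y,z) \in [f(\Omega)] \text{ for almost every } z \in Z\}.$$
\end{definition}

Since $[f(\Omega)]$ is analytic, $D_f$ is a bundle by the Kond\^{o}-Tugu\'{e} theorem. The definition ignores whatever part of $R$ is sent to a null subset of a leaf. We have no control over that part, and the content of the next lemma is that we do not need any.

\begin{lemma} \label{T:mono}
Let $f$ and $f'$ be Borel reductions of $R$ and $R'$ to $\E$. If $R \leq_B R'$, then $D_f \preccurlyeq D_{f'}$.
\end{lemma}

\begin{proof}
Let $\Omega$ and $\Omega'$ be the underlying spaces, $h$ a Borel reduction of $R$ to $R'$, and $g = f' \circ h$. Both $f$ and $g$ reduce $R$ to $\E$, so
\begin{equation} \label{E:both}
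f(\omega_1) \mathrel{\E} f(\omega_2) \iff g(\omega_1) \mathrel{\E} g(\omega_2), \qquad \omega_1, \omega_2 \in \Omega.
\end{equation}
Let $P$ be the set of all $(x,y,y',z)$ for which there is an $\omega \in \Omega$ with
$$f(\omega) \mathrel{\E} (x,y,z), \qquad g(\omega) \in \{x\} \times \{y'\} \times Z.$$
This set is analytic. By \eqref{E:both}, each triple $(x,y,z)$ admits at most one such $y'$. Hence
$$\Theta = \{(x,y,y') \mid (x,y,y',z) \in P \text{ for almost every } z\}$$
is analytic and contains at most one point over each $(x,y)$. Lemma \ref{T:extend} provides a Borel map $\theta: X \times Y \to Y$ whose graph contains $\Theta$. We check that $\theta$ witnesses $D_f \preccurlyeq D_{f'}$.

Fix $(x,y) \in D_f$. By the Jankov-von Neumann theorem there are a conull Borel set $W_y \subseteq Z$ and a Borel map $\omega_y: W_y \to \Omega$ such that
\begin{equation} \label{E:select}
f(\omega_y(z)) \mathrel{\E} (x,y,z), \qquad z \in W_y.
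\end{equation}
Put $k_y = g \circ \omega_y$. By \eqref{E:both} and \eqref{E:select}, $k_y$ reduces $E_x|W_y$ to $\E$. Corollary \ref{T:leaf} gives a $y'$ such that $k_y$ maps almost all of $W_y$ into $\{x\} \times \{y'\} \times Z$, and $[k_y(W_y)]$ contains almost all of that leaf. The first conclusion says that $(x,y,y') \in \Theta$, so $y' = \theta(x,y)$. Since $k_y(W_y) \subseteq f'(\Omega')$, the second says that $(x,y') \in D_{f'}$.

Finally suppose that $(x,y_1), (x,y_2) \in D_f$ and $\theta(x,y_1) = \theta(x,y_2)$. Then $[k_{y_1}(W_{y_1})]$ and $[k_{y_2}(W_{y_2})]$ contain almost all of the same leaf, so they intersect. Thus $k_{y_1}(z_1) \mathrel{\E} k_{y_2}(z_2)$ for some $z_1, z_2$. Using \eqref{E:both} and \eqref{E:select} once more, $(x,y_1,z_1) \mathrel{\E} (x,y_2,z_2)$, and so $y_1 = y_2$.
\end{proof}

Taking $R = R'$, we see that the $\sim$-class of $D_f$ does not depend on $f$. We write $D(R)$ for any representative. Here is our answer to Problem \ref{P:dim}.

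\begin{theorem} \label{T:dim}
On the equivalence relations which are Borel reducible to $\E$, the map $D$ has the following properties.
\begin{enumerate}
\item If $R \leq_B R'$, then $D(R) \preccurlyeq D(R')$.
\item $D(\E_A) \sim A$ for every Borel bundle $A$.
\item $D$ takes countable disjoint unions to sums.
\item If $R$ is countable, then $D(R)$ is a Borel bundle.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Lemma \ref{T:mono}. For (2), compute the dimension from the inclusion map. For (3), let $f_n$ reduce $R_n$ to $\E$, and follow $f_n$ by $(x,y,z) \mapsto (x, n \cat y, z)$. Together these maps form a reduction $f$ of the disjoint union, with $D_f = \bigoplus D_{f_n}$. In (4) any reduction $f$ is countable-to-one, so its range, the saturation of its range, and $D_f$ are all Borel.
\end{proof}

\begin{corollary} \label{T:retract}
For Borel bundles $A$ and $B$,
$$A \preccurlyeq B \iff \E_A \emb \E_B \iff \E_A \leq_B \E_B.$$
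The poset of Borel bundles modulo $\sim$ is a retract of the initial segment of $\cs$ determined by $\E$.
\end{corollary}

\begin{proof}
Combine \eqref{E:easy} with Theorem \ref{T:dim}.
\end{proof}

\section{$\cs$ is not a lattice} \label{S:lat}

We may now look for an obstruction among bundles. For a Borel set $S \subseteq X$ let $I_S = S \times \{\bar{0}\}$, where $\bar{0}$ is the zero sequence, and let $I = I_X$. This is the bundle of constant multiplicity one.

Our second bundle comes from the classical diagonal construction. Since $X$ is a Cantor set, there is a closed set $\mathcal{U} \subseteq X \times (X \times Y)$ whose sections $\mathcal{U}_x$ run through all closed subsets of $X \times Y$ (\cite[22.3]{K1}). For the rest of this section we set
\begin{equation} \label{E:A}
A = \{(x,y) \mid (x,y) \in \mathcal{U}_x\}, \qquad U = \{x \mid A_x \text{ has exactly one point}\}.
\end{equation}
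Then $A$ is closed. Over $U$ it has the same multiplicity as $I$, but the two cannot be matched up there.

\begin{lemma} \label{T:diag}
No Borel function $s: X \to Y$ satisfies $s(x) \in A_x$ for all $x \in U$.
\end{lemma}

\begin{proof}
Given a Borel function $s$, define $u: X \to \N$ by $u(x) = s(x)(0) + 1$. The graph of $u$ is Borel, so it is the image of a closed set $F \subseteq Y$ under a continuous bijection $\gamma$ (\cite[13.7]{K1}). The set
$$C = \{(x, n \cat y) \mid y \in F, \; \gamma(y) = (x,n)\}$$
is closed in $X \times Y$. Each $C_x$ consists of a single sequence, whose first term is $u(x)$. Choose $x_0$ with $\mathcal{U}_{x_0} = C$. Then $A_{x_0} = C_{x_0}$, so $x_0 \in U$. The only point of $A_{x_0}$ begins with $s(x_0)(0) + 1$, and therefore it is not $s(x_0)$.
\end{proof}

It follows that every lower bound of $A$ and $I$ is too small somewhere on $U$, and every upper bound is too large somewhere on $U$.

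\begin{lemma} \label{T:bounds} ${}$
\begin{enumerate}
\item If $L$ is a bundle with $L \preccurlyeq A$ and $L \preccurlyeq I$, then $L_x$ is empty for some $x \in U$.
\item If $J$ is a bundle with $A \preccurlyeq J$ and $I \preccurlyeq J$, then $J_x$ has at least two points for some $x \in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $L \preccurlyeq I$, each section of $L$ has at most one point. By Lemma \ref{T:extend}, $L$ is contained in the graph of a Borel function $\ell: X \to Y$. Let $\theta$ witness $L \preccurlyeq A$, and put $s(x) = \theta(x, \ell(x))$. Then $s(x) \in A_x$ whenever $L_x$ is nonempty. By Lemma \ref{T:diag} this cannot happen for all $x \in U$.

(2) Let $\theta$ and $\theta'$ witness $A \preccurlyeq J$ and $I \preccurlyeq J$, and consider the Borel set
$$P = \{(x,y) \in A \mid \theta(x,y) = \theta'(x, \bar{0})\}.$$
As $\theta(x, \cdot)$ is injective on $A_x$, each section of $P$ has at most one point. So $P$ is contained in the graph of a Borel function $s$. If $x \in U$ and $J_x$ has only one point, then $\theta$ sends the point of $A_x$ to $\theta'(x, \bar{0})$, which means that $s(x) \in A_x$. By Lemma \ref{T:diag} this cannot happen for all $x \in U$.
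\end{proof}

\begin{theorem} \label{T:main}
There are treeable countable Borel equivalence relations $E$ and $F$ such that the following hold for every equivalence relation $R$ on a standard Borel space.
\begin{enumerate}
\item If $R \leq_B E$ and $R \leq_B F$, then there is a treeable countable Borel equivalence relation $G$ with
$$G \emb E, \qquad G \emb F, \qquad G \not\leq_B R.$$
\item If $E \leq_B R$ and $F \leq_B R$, then there is a treeable countable Borel equivalence relation $G$ with
$$E \emb G, \qquad F \emb G, \qquad R \not\leq_B G.$$
\end{enumerate}
\end{theorem}

\begin{proof}
Take $E = \E_A$ and $F = \E_I$, with $A$ as in \eqref{E:A}.

(1) Here $R \leq_B E \leq_B \E$, so $L = D(R)$ is defined. By Theorem \ref{T:dim}, $L \preccurlyeq A$ and $L \preccurlyeq I$. Lemma \ref{T:bounds}(1) gives an $x \in U$ for which $L_x$ is empty. Let $B = I_{\{x\}}$ and $G = \E_B$. Since $A_x$ is nonempty, $B \preccurlyeq A$ and $B \preccurlyeq I$, so $G$ embeds invariantly in $E$ and $F$ by \eqref{E:easy}. If $G \leq_B R$, then $B \preccurlyeq L$ by Theorem \ref{T:dim}, and this is impossible over $x$.

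(2) If $R \not\leq_B \E$, we may simply take $G = \E$. Otherwise $J = D(R)$ is defined, and $A \preccurlyeq J$, $I \preccurlyeq J$. Lemma \ref{T:bounds}(2) gives an $x \in U$ for which $J_x$ has at least two points. Let
$$B = A \oplus I_{X \setminus \{x\}}, \qquad G = \E_B.$$
Plainly $A \preccurlyeq B$. Also $I \preccurlyeq B$: use the second summand over $X \setminus \{x\}$, and the point of $A_x$ over $x$. So $E$ and $F$ embed invariantly in $G$. If $R \leq_B G$, then $J \preccurlyeq B$ by Theorem \ref{T:dim}. This is impossible, because $B_x$ has exactly one point.
\end{proof}

\begin{corollary} \label{T:classes}
Let $\mathcal{K}$ be any class of equivalence relations on standard Borel spaces which contains the treeable countable Borel ones. Let $\leq$ be any preorder on $\mathcal{K}$ which is implied by $\emb$ and implies $\leq_B$. Then $E$ and $F$ have no greatest lower bound and no least upper bound in $(\mathcal{K}, \leq)$.

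In particular $\cs$ is neither a meet-semilattice nor a join-semilattice. The same is true of the bireducibility types of treeable, of Borel, and of analytic equivalence relations.
\end{corollary}

\begin{proof}
Given a lower or upper bound $R$, Theorem \ref{T:main} produces a bound $G \in \mathcal{K}$ of the same kind which shows that $R$ is not optimal.
\end{proof}

\begin{remark} \label{R:pointwise}
The pointwise minimum of the multiplicities of $A$ and $I$ is the characteristic function of the projection of $A$ to $X$. This projection is not Borel. (Otherwise its complement would be the projection of some $\mathcal{U}_{x_0}$, and $x_0$ would belong to both or neither.) So no Borel bundle has the multiplicities required of a meet. There are analytic bundles which do have them, but by Lemma \ref{T:bounds}(1) none of these lies below $A$. Thus multiplicities alone would not have sufficed for Theorem \ref{T:main}.
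\end{remark}

\section{Discarding null sets} \label{S:null}

In this last section we confirm that the obstruction lies entirely in the center. Fix a Borel probability measure $m$ on $X$. For arbitrary bundles $A$ and $B$, write $A \preccurlyeq_m B$ if $A \cap (S \times Y) \preccurlyeq B$ for some $m$-conull Borel set $S$. Let $K$ be the well-ordered set $\{0, 1, 2, \dots\} \cup \{\aleph_0, 2^{\aleph_0}\}$.

\begin{proposition} \label{T:null}
The map which sends $A$ to the function $x \mapsto |A_x|$ induces an order isomorphism from the bundles, modulo mutual $\preccurlyeq_m$, onto the $m$-measurable $K$-valued functions, modulo null sets. This poset is a complete lattice.
\end{proposition}

\begin{proof}
An analytic set is countable or has cardinality $2^{\aleph_0}$. The sets $\{x \mid |A_x| \geq n\}$ and $\{x \mid A_x \text{ is uncountable}\}$ are analytic (for the latter, see \cite[29.19]{K1}). So $|A_x|$ is a measurable $K$-valued function, and it is clearly monotone in $A$.

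Choose increasing Borel sets $Y_\kappa \subseteq Y$ $(\kappa \in K)$ with $|Y_\kappa| = \kappa$, the largest being $Y$. A Borel function $d: X \to K$ is the multiplicity function of $\{(x,y) \mid y \in Y_{d(x)}\}$, and these model bundles are ordered in the same way as their functions. It remains to show that $A$ is equivalent to its model, up to a null set. We may work over a Borel set $S$ on which $|A_x|$ has a constant value $\kappa$, and assume that $A \subseteq S \times Y$.

If $\kappa \leq \aleph_0$, then $A$ lies in a Borel set with countable sections (\cite[35.13]{K1}), and so it is covered by the graphs of Borel functions $g_n: S \to Y$. After a null set is removed from $S$, the analytic sets $\{x \mid g_n(x) \in A_x\}$ are all Borel. Listing the points of $A_x$ in their order of first appearance among the $g_n(x)$, we get a fiberwise Borel bijection with $S \times Y_\kappa$.

If $\kappa = 2^{\aleph_0}$, then $A \preccurlyeq S \times Y$ trivially. For the converse let $\pi: Y \to A$ be a continuous surjection. For each $x \in S$, the usual proof of the perfect set theorem gives a continuous $\gamma: 2^\N \to Y$ such that $\pi \circ \gamma$ is an injection into $\{x\} \times A_x$. The set of such pairs $(x, \gamma)$ is Borel in $X \times C(2^\N, Y)$. So $\gamma$ can be chosen as a Borel function of $x$, off a null set. Composing with a Borel injection $Y \to 2^\N$ shows that $S \times Y \preccurlyeq_m A$.

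Completeness now follows from the construction in \cite[Section 6]{S}. Given any family $\{d^\alpha\}$ of measurable functions, form
$$S_{\leq \kappa} = \bigwedge_\alpha \{x \mid d^\alpha(x) \leq \kappa\}, \qquad S_\kappa = S_{\leq \kappa} \setminus \bigvee_{\lambda < \kappa} S_{\leq \lambda}$$
in the measure algebra of $m$. Since $K$ is well-ordered with a largest element, the $S_\kappa$ partition $X$. Let $d$ be equal to $\kappa$ on $S_\kappa$, so that $\{d \leq \kappa\} = S_{\leq \kappa}$. A function $d'$ dominates every $d^\alpha$ if and only if $\{d' \leq \kappa\} \subseteq S_{\leq \kappa}$ for all $\kappa$, which is to say that $d' \geq d$. Hence all suprema exist, and therefore all infima do too.
\end{proof}

In particular the two bundles of Section \ref{S:lat} acquire a meet and a join as soon as we may neglect the null sets of any one measure on $X$. Conley and Miller (\cite{CM}) study a different weakening of $\leq_B$, \textit{measure reducibility}, in which a reduction is required almost everywhere for each measure separately. Definition \ref{D:dim} depends on having a single Borel reduction to $\E$, and we do not decide here whether measure reducibility gives a lattice.

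\begin{thebibliography}{JKL}

\bibitem[AK]{AK} S. Adams and A. S. Kechris, \textit{Linear algebraic groups and countable Borel equivalence relations}, J. Amer. Math. Soc. \textbf{13} (2000), 909--943.

\bibitem[CK]{CK} R. Chen and A. S. Kechris, \textit{Structurable equivalence relations}, Fund. Math. \textbf{242} (2018), 109--185.

\bibitem[CM]{CM} C. T. Conley and B. D. Miller, \textit{Measure reducibility of countable Borel equivalence relations}, Ann. of Math. (2) \textbf{185} (2017), 347--402.

\bibitem[H1]{H1} G. Hjorth, \textit{Bi-Borel reducibility of essentially countable Borel equivalence relations}, J. Symbolic Logic \textbf{70} (2005), 979--992.

\bibitem[H2]{H2} G. Hjorth, \textit{Treeable equivalence relations}, J. Math. Log. \textbf{12} (2012), 1250003.

\bibitem[JKL]{JKL} S. Jackson, A. S. Kechris, and A. Louveau, \textit{Countable Borel equivalence relations}, J. Math. Log. \textbf{2} (2002), 1--80.

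\bibitem[K1]{K1} A. S. Kechris, \textit{Classical Descriptive Set Theory}, Graduate Texts in Mathematics 156, Springer, New York, 1995.

\bibitem[K2]{K2} A. S. Kechris, \textit{The Theory of Countable Borel Equivalence Relations}, Cambridge Tracts in Mathematics, Cambridge University Press, 2024.

\bibitem[KM]{KM} A. S. Kechris and H. L. Macdonald, \textit{Borel equivalence relations and cardinal algebras}, Fund. Math. \textbf{235} (2016), 183--198.

\bibitem[S]{S} D. Sherman, \textit{On the dimension theory of von Neumann algebras}, Math. Scand. \textbf{101} (2007), 123--147.

\bibitem[Ta]{Ta} A. Tarski, \textit{Cardinal Algebras}, Oxford University Press, New York, 1949.

\bibitem[Th]{Th} S. Thomas, \textit{Some applications of superrigidity to Borel equivalence relations}, in Set Theory (Piscataway, NJ, 1999), DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 58, Amer. Math. Soc., Providence, 2002, 129--134.

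\bibitem[To]{To} J. Tomiyama, \textit{Generalized dimension function for $W^*$-algebras of infinite type}, T\^{o}hoku Math. J. (2) \textbf{10} (1958), 121--129.

\end{thebibliography}

\end{document}
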